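\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\title[Continuous calibrations in codimension one]{Continuous calibrations in codimension one: perimeter bounds and H\"older vector fields of least norm}
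\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on a Riemannian manifold of dimension at most seven, a vector field of length at most one with locally bounded divergence can be replaced by a locally H\"older continuous field with the same bound, the same divergence and the same fluxes. It follows that, in these dimensions, every cohomology class of codimension one on a closed oriented manifold contains a H\"older continuous form of least comass, and that every homologically area-minimizing hypersurface has a H\"older continuous calibration. We also show that a locally bounded function satisfying a perimeter bound is the divergence of a continuous field whose length does not exceed the constant in that bound. All these statements fail from dimension eight on. The main tools are a calibration for nested families of almost minimizers of the perimeter and an average over scales in which the errors cancel exactly.
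\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The standard way to show that a hypersurface minimizes area is to exhibit a calibration \cite{HL}, that is, a divergence-free vector field of length at most one which coincides with the unit normal along the hypersurface. In codimension one the method is complete. Federer \cite{Fed} proved that every homologically area-minimizing hypersurface of a closed oriented Riemannian manifold $M$ of dimension $n$ is calibrated, and that the comass norm
\begin{equation}\label{eq:comass}
\|c\| := \inf\big\{ \|\theta\|_{L^\infty} : \theta \text{ is a smooth closed $(n-1)$-form in the class } c \big\}
\end{equation}
of each $c\in H^{n-1}(M;\R)$ is attained by a weakly closed form. These forms come from duality and weak--$*$ compactness, so they are merely bounded and measurable. In particular, they have no pointwise meaning on the hypersurfaces which they calibrate.

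It is thus natural to ask whether they can be chosen continuous. For $n=2$ this is the problem of finding a $C^1$ critical subsolution of a Hamilton--Jacobi equation. It was solved by Fathi and Siconolfi \cite{FS}, and Bernard \cite{Ber} later obtained a $C^{1,1}$ subsolution. For $n\ge8$ the answer is negative, because minimizers can be singular. Liu \cite[Theorem 1.3]{Liu} shows that discontinuities may be unavoidable even if the homology class contains a smooth minimizer; he records there a question of Freedman on the best regularity of calibrations, which are known in holography as bit threads \cite{FH}. Continuity of an optimal calibration, or more, is an assumption in the work of Bangert and Cui \cite{BC} on calibrated laminations, while Backus \cite{Bac} constructs laminations starting from measurable calibrations. To the best of our knowledge, the existence of continuous optimal calibrations for a general metric has remained open in all the dimensions $3\le n\le7$.

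The same difficulty appears in the theory of divergence-measure fields. Let $\Omega\subset\R^n$ be open, and suppose that a function $h$ satisfies the perimeter bound
\begin{equation}\label{eq:PB}
\Big|\int_U h\,dx\Big|\le L\,P(U)\quad\text{ for all smooth open sets } U\Subset\Omega .
\end{equation}
Refining results of Phuc and Torres \cite{PT}, Comi and Leonardi \cite[Proposition 4.19 and Lemma 4.21]{CL} prove, for a large class of measures on Lipschitz domains, that such a bound passes from sets to $BV$ functions with the same constant. By duality they obtain a field $F$ with $\dv F=h$ and $|F|\le L$. Their regularization of this field \cite[Proposition 4.23]{CL} perturbs the divergence and replaces $L$ with $L(1+1/j)$. Continuous solutions of $\dv F=h$ are provided by \cite{BB,DPP}, but without the optimal bound. As for a given optimal field, Chambolle, Goldman and Novaga \cite{CGN} relate its Lebesgue points to the regular points of the calibrated boundaries in low dimension, and Leonardi and Saracco \cite{LS} show that the rigidity property behind results of this kind fails for $n\ge4$. One should therefore expect to select a good field, rather than to prove that all of them are good.

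In this paper we show that such a selection is always possible if $n\le7$. Let $M$ be any Riemannian manifold without boundary, and let $F$ be a vector field with $|F|\le1$ and $\dv F\in L^\infty_\loc(M)$. If $T$ is a vector measure which is locally the gradient of a $BV$ function, and $(F,T)$ denotes the Anzellotti pairing, then
\[
\cD_F(T):=\big(|T|-(F,T)\big)(M)\in[0,+\infty]
\]
measures how far $F$ is from calibrating $T$. Our main result, Theorem \ref{thm:main}, states that for $2\le n\le 7$ there are an exponent $\alpha=\alpha(n)>0$ and a field $G$ such that
\begin{equation}\label{eq:intro_main}
G\in C^{0,\alpha}_\loc(M;TM),\qquad |G|\le1,\qquad \cD_G(T)\le\cD_F(T)\ \text{ for every } T .
\end{equation}
The last property implies that $G$ calibrates whatever $F$ calibrates, that $\dv G=\dv F$, and that $G$ has the same cohomology class as $F$ on a closed manifold and the same normal trace on a Lipschitz domain.

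As a consequence, for $n\le7$ the infimum in \eqref{eq:comass} is attained by a H\"older continuous form, and every homologically area-minimizing hypersurface has a H\"older continuous calibration (Corollary \ref{cor:closed}). For $h\in L^\infty_\loc(\Omega)$ we obtain in Corollary \ref{cor:PB} that
\[
\eqref{eq:PB}\ \text{ holds}\quad\iff\quad h=\dv G\ \text{ for some } G\in C^{0,\alpha}_\loc(\Omega;\R^n) \text{ with } |G|\le L .
\]
Moreover, the Euler--Lagrange equation of the total variation with locally bounded right-hand side holds with a continuous field, so that no pairing is needed to state it (Corollary \ref{cor:EL}).

The proof resembles the scheme of \cite{CL} in two respects: information on sets is transferred to $BV$ functions through the coarea formula with no loss in the constant, and duality then produces the field. Here we dualize over a compact convex set $\cK$ of H\"older fields, in place of a ball of $L^\infty$. We are then left with the task of finding, for one $T$ at a time, some $Z\in\cK$ with $\cD_Z(T)\le\cD_F(T)$, and no condition is imposed on $\dv Z$. To this end we replace $T$ with a minimizer $T+Dv$ of the defect, penalized by $\lambda$ times a weighted $L^1$ norm of $v$. This is a variant of the $L^1$ total variation model, or flat norm with scale \cite{CE,MV}, used in the spirit of the selection principle of \cite{CiL}. The level sets of the minimizer are nested almost minimizers of the perimeter, and Theorem \ref{thm:local} calibrates all of them with a single field $Z_\lambda$ which is regular at scale $1/\lambda$. As in Solomon's work on minimal foliations \cite{Sol}, neighboring leaves are compared by means of the Harnack inequality.

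A single $Z_\lambda$ need not be as good as $F$. However, if $m(\lambda)\ge0$ is the minimum of the penalized problem, we prove that
\begin{equation}\label{eq:intro_key}
\cD_{Z_\lambda}(T)\le\cD_F(T)-m(\lambda)+K\big(m(\lambda)-m(\lambda/2)\big)
\end{equation}
for a dimensional constant $K$. If we average over $\lambda=2^j$ with weights proportional to $(1-1/K)^j$, the terms involving $m$ telescope to a nonpositive number. The geometric decay of the weights gives the H\"older modulus.

The restriction $n\le7$ cannot be removed (Example \ref{ex:cone}). We do not determine the best exponent. It is at most $1/2$ in \eqref{eq:intro_main} (Example \ref{ex:half}), and we leave open whether divergence-free calibrations can be chosen Lipschitz when $3\le n\le7$.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper, $(M,g)$ is a smooth connected Riemannian manifold without boundary, of dimension $n\ge2$. It need not be compact, complete or orientable; in particular, it can be a domain of $\R^n$. We write $V$ for the volume measure, $d$ for the distance and $B(x,\rho)$ for the metric balls, and we identify vectors with covectors. The Euclidean balls centered at the origin of $\R^n$ and $\R^{n-1}$ are denoted by $B_\rho$ and $B'_\rho$. The letter $C$ stands for constants which depend only on $n$ and may change from line to line. For $BV$ functions and sets of finite perimeter we refer to \cite{AFP,Mag}.

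\subsection{Closed measures and pairings}
We denote by $\cZ(M)$ the space of vector-valued Radon measures $T$, possibly of infinite total variation, which are locally of the form $Du$ with $u\in BV_\loc$. On an open set diffeomorphic to a ball we have $T=Du$ for a single function $u$. We also set
\[
\cX(M):=\{F\in L^\infty(M;TM):\dv F\in L^\infty_\loc(M)\}.
\]
For $F\in\cX(M)$ and $T\in\cZ(M)$, the pairing $(F,T)$ of Anzellotti \cite{Anz} is defined, on any open set where $T=Du$, by
\begin{equation}\label{eq:pairing}
\int\varphi\,d(F,T)=-\int u\,\dv(\varphi F)\,dV
\end{equation}
for Lipschitz functions $\varphi$ with compact support in that set. The right-hand side does not change if a constant is added to $u$, so the local definitions are compatible. By mollifying $u$ in charts one sees that $(F,T)$ is a Radon measure with
\[
|(F,T)|\le\|F\|_{L^\infty}|T|,
\]
and that $(F,T)=F\cdot T$ if $F$ is continuous or $T\ll V$. For an arbitrary continuous field $Z$ we set $(Z,T):=Z\cdot T$.

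\begin{definition}
Let $F$ be continuous or belong to $\cX(M)$, with $|F|\le1$, and let $T\in\cZ(M)$. We consider the nonnegative measure $e_F(T):=|T|-(F,T)$, and we call $\cD_F(T):=e_F(T)(M)$ the \emph{defect} of $F$ on $T$. We say that $F$ \emph{calibrates} $T$ if $\cD_F(T)=0$.
\end{definition}

A continuous field $Z$ with $|Z|\le1$ calibrates $T$ if and only if $T=Z|T|$.

\subsection{Almost minimizers}
Let $A\subset M$ be open and $\Lambda\ge0$. We say that $u\in BV_\loc(A)$ is a \emph{$\Lambda$-minimizing function} in $A$ if
\[
|Du|(U)\le|D(u+w)|(U)+\Lambda\int|w|\,dV
\]
for all open sets $U\Subset A$ and all $w\in BV(U)$ with compact support in $U$. A set $E$ of locally finite perimeter is a \emph{$\Lambda$-minimizing set} in $A$ if
\[
P(E;U)\le P(E';U)+\Lambda\, V(E\triangle E')\quad\text{ whenever } E\triangle E'\Subset U\Subset A .
\]
Sets are identified up to negligible ones, and $\partial E$ denotes the support of $D\chi_E$. The next lemma adapts an argument of \cite{BDG}.

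\begin{lemma}\label{lem:levels}
If $u$ is a $\Lambda$-minimizing function in $A$, then $E_t:=\{u>t\}$ is a $\Lambda$-minimizing set in $A$ for a.e. $t\in\R$.
\end{lemma}

\begin{proof}
Let $t$ be such that $E_t$ has locally finite perimeter, and let $\eps>0$. We write $u=u_1+u_2$ with $u_1=\min\{t+\eps,\max\{t,u\}\}$. The coarea formula gives $|Du|=|Du_1|+|Du_2|$, while $|D(u+w)|\le|D(u_1+w)|+|Du_2|$. Hence $u_1$ is $\Lambda$-minimizing, and by homogeneity so is $u_\eps:=(u_1-t)/\eps$. Moreover, $u_\eps\to\chi_{E_t}$ in $L^1_\loc(A)$ as $\eps\to0$.

Given $E'$ with $E_t\triangle E'\Subset U$, we choose $\varphi\in C^1_c(U;[0,1])$ equal to $1$ near the closure of $E_t\triangle E'$. Comparing $u_\eps$ with $\varphi\chi_{E'}+(1-\varphi)u_\eps$, we get
\[
\int\varphi\,d|Du_\eps|\le\int\varphi\,d|D\chi_{E'}|+\int\big(|\nabla\varphi|+\Lambda\varphi\big)|\chi_{E'}-u_\eps|\,dV .
\]
The last integral tends to $\Lambda V(E_t\triangle E')$. We conclude by lower semicontinuity, since $|D\chi_{E_t}|=|D\chi_{E'}|$ on $\{\varphi<1\}$.
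\end{proof}

The dimension enters our arguments only through the following classical result. It combines compactness and $\eps$-regularity for almost minimizers (see \cite[Chapters 21 and 26]{Mag}, and \cite{Bom,DS,DPM} for integrands depending on the point) with the fact, due to Simons \cite{Sim}, that for $n\le 7$ a nontrivial perimeter minimizer in $\R^n$ is a half-space \cite[Theorem 17.3]{Giu}.

\begin{theorem}\label{thm:classical}
Let $2\le n\le7$, $R_j\to+\infty$ and $\Lambda_j\to0$. Let $g_j$ be smooth metrics on $B_{R_j}$ converging to the Euclidean one in $C^2_\loc(\R^n)$, and let $E_j$ be $\Lambda_j$-minimizing sets in $(B_{R_j},g_j)$ with $\partial E_j\cap B_1\ne\emptyset$. Then, up to a subsequence, $E_j$ converges in $L^1_\loc$ to a half-space $\{x\cdot e>a\}$ with $|e|=1$ and $|a|\le1$. In orthonormal coordinates $x=(x',x_n)$ with $e_n=e$, for every $R\ge2$ and all large $j$, the set $E_j$ coincides in $B'_R\times(-R,R)$ with $\{x_n>f_j(x')\}$, where $f_j\to a$ in $C^{1,1/4}(B'_R)$.
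\end{theorem}

\subsection{Scale functions}
Let $\cG$ be the class of smooth metrics on $\overline{B_1}\subset\R^n$, seen as matrix fields, such that $g(0)=I$ and $g-I$, $Dg$, $D^2g$ have Euclidean norm at most $1/10$ at every point. This class is invariant under rotations. We call a pair $(x,\rho)\in M\times(0,+\infty)$ \emph{good} if, after identifying $T_xM$ isometrically with $\R^n$, the map $\Psi_{x,\rho}(y):=\exp_x(\rho y)$ is an embedding of $\overline{B_1}$ and $\rho^{-2}\Psi_{x,\rho}^*g\in\cG$. In this case $\Psi_{x,\rho}(B_t)=B(x,t\rho)$ for $t\le1$, and $(x,\rho')$ is good for all $\rho'<\rho$.

\begin{definition}
A \emph{scale function} for $F\in\cX(M)$ is a $\frac1{10}$-Lipschitz function $r:M\to(0,+\infty)$ such that $(x,r(x))$ is good for all $x\in M$ and $|\dv F|\le1/r$ almost everywhere.
\end{definition}

\begin{lemma}\label{lem:scale}
Every $F\in\cX(M)$ has a scale function $r$. Moreover, given $s\in(0,\frac1{10}]$ and $\lambda\ge1$, there exist at most countably many points $x_i$ and Lipschitz functions $\zeta_i\ge0$ such that, setting $\rho_i:=r(x_i)/\lambda$,
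\begin{enumerate}
\item the balls $B(x_i,s\rho_i)$ form a locally finite family, and each point belongs to at most $C$ of them;
\item $\supp\zeta_i\subset\overline{B(x_i,s\rho_i/2)}$, $\ \sum_i\zeta_i=1$ and $|\nabla\zeta_i|\le C\lambda/(sr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R(x)$ be the supremum of those $\rho\le1$ such that $(x,\rho)$ is good and $|\dv F|\le1/\rho$ a.e. in $B(x,\rho)$. The function $R$ is locally bounded away from zero. Hence $r(x):=\frac1{10}\inf_y(R(y)+d(x,y))$ is positive, $\frac1{10}$-Lipschitz and smaller than $R$, so it is a scale function.

Now we take a maximal disjoint family of balls $B(x_i,s\rho_i/10)$. By maximality and the Lipschitz bound on $r$, the closed balls of radii $s\rho_i/4$ cover $M$. The balls $B(x_i,s\rho_i)$ which meet $B(x,sr(x)/\lambda)$ have radii comparable with $sr(x)/\lambda$, so that (1) follows by comparing volumes in the chart $\Psi_{x,r(x)}$. We obtain (2) by normalizing the functions $\big(1-2d(\cdot,x_i)/(s\rho_i)\big)^+$, whose sum is at least $1/2$.
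\end{proof}

If $d(x,y)<r(x)$, there is a unique minimizing geodesic from $y$ to $x$. Denoting by $\Pi$ the parallel transport along it, we set
\[
\osc_Z(x,y):=|Z(x)-\Pi Z(y)| .
\]
The Christoffel symbols of the metrics in $\cG$ are bounded by $C$. Therefore, in a good chart, parallel transport along a geodesic of rescaled length $t\le 1$ differs from the identity by at most $Ct$.

\section{Calibration of nested almost minimizers}\label{sec:local}

The normal to a single smooth almost minimizer is easily extended to a field with bounded divergence. Here we show that this can be done simultaneously for a whole nested family, with bounds which do not depend on the number of leaves or on their mutual distances. The leaves are allowed to touch each other.

\begin{theorem}\label{thm:local}
Let $2\le n\le7$. There exists $s=s(n)\in(0,\frac1{10}]$ with the following property. If $g\in\cG$ and $\cE$ is a family of $2$-minimizing sets in $(B_1,g)$, totally ordered by inclusion, then there is a vector field $Z$ on $B_s$ such that
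\begin{enumerate}
\item $|Z|_g\le1$;
\item $\|Z\|_{C^{0,1/4}(B_s)}\le C$ and $\|\dv_gZ\|_{L^\infty(B_s)}\le C$;
\item $D\chi_E=Z\,|D\chi_E|$ in $B_s$ for all $E\in\cE$.
\end{enumerate}
\end{theorem}

\begin{proof}
Once $s$ is chosen, we discard the sets whose boundary does not meet $B_s$, for which (3) is empty. If no set is left, we take $Z=0$. We divide the proof into five steps.
\medskip

\textit{Step one: a common graph representation.}

We fix $E_0\in\cE$ and a point of its reduced boundary in $B_s$, and we rotate the coordinates so that the Euclidean inner normal of $E_0$ at that point is $e_n$. We claim that, if $s$ is small enough in terms of $n$, then for every $E\in\cE$ the set $s^{-1}E$ coincides in $Q:=B'_4\times(-4,4)$ with $\{x_n>f(x')\}$, where
\begin{equation}\label{eq:graph}
|f|\le2,\qquad|\nabla f|\le1,\qquad[\nabla f]_{C^{0,1/4}(B_4')}\le1 .
\end{equation}
Otherwise there are counterexamples $g_j,E_{0,j},E_j$ with $s=s_j\to0$. The sets $s_j^{-1}E_{0,j}$ and $s_j^{-1}E_j$ are $2s_j$-minimizing for the metrics $g_j(s_j\,\cdot)$, so Theorem \ref{thm:classical} applies to both sequences. The first limit has inner normal $e_n$, because the convergence is $C^1$. The two limits are nested half-spaces, and therefore the second one has inner normal $e_n$ as well. Theorem \ref{thm:classical} now gives \eqref{eq:graph} for large $j$, a contradiction.

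We fix such an $s$ and work from now on in the dilated coordinates, writing again $g$ for the metric $g(s\,\cdot)$. The family $\cE$ corresponds to a totally ordered family $\mathcal F$ of functions satisfying \eqref{eq:graph}. It suffices to construct $Z$ on the convex set $Q_0:=B'_2\times(-4,4)$, which contains $B_1$.
\medskip

\textit{Step two: one graph.}

Let $J:=\sqrt{\det g}$ and
\[
\Phi(x,\xi):=J(x)\sqrt{g^{ij}(x)\xi_i\xi_j},\qquad N(x,W):=\frac{|W|_{g(x)}}{J(x)} .
\]
We look for $Z$ in the form $W/J$, so that $|Z|_g=N(x,W)$ and $\dv_gZ=J^{-1}\dv W$, with the Euclidean divergence on the right. For $f\in\mathcal F$ we set
\[
\xi_f(x'):=(-\nabla f(x'),1),\qquad Y_f(x'):=\nabla_\xi\Phi\big((x',f(x')),\xi_f(x')\big).
\]
On the graph of $f$, the vector $Y_f/J$ is the inner unit normal with respect to $g$. The area of the graph is $\int\Phi((x',f),\xi_f)\,dx'$. Comparing $f$ with $f+t\varphi$, for $\varphi\in C^1_c(B_4')$, and letting $t\to0^\pm$, we deduce from the minimality that
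\[
\Big|\int\big(\partial_{x_n}\Phi\,\varphi-Y_f'\cdot\nabla\varphi\big)\,dx'\Big|\le C\int|\varphi|\,dx',
\]
where $Y_f'$ consists of the first $n-1$ components of $Y_f$. Thus $Y_f$, seen as a field on $Q$ independent of $x_n$, satisfies
\begin{equation}\label{eq:divY}
|\dv Y_f|=|\dv_{x'}Y_f'|\le C .
\end{equation}
There is a dimensional constant $C_0$ such that $N(x,\cdot)\le(1+C_0|x-y|)N(y,\cdot)$ for $x,y\in Q$. We define
\[
a_f(x):=\frac1{1+C_0|x_n-f(x')|},\qquad W_f:=a_fY_f .
\]
Since $a_f$ is Lipschitz, \eqref{eq:graph} and \eqref{eq:divY} yield
\begin{equation}\label{eq:Wf}
N(x,W_f(x))\le1,\qquad\|W_f\|_{C^{0,1/4}(Q)}\le C,\qquad|\dv W_f|\le C ,
\end{equation}
and $W_f=Y_f$ on the graph of $f$.
\medskip

\textit{Step three: two graphs.}

Let $f\le k$ belong to $\mathcal F$, and let $\tau:=k-f\in[0,4]$. We first show that
\begin{equation}\label{eq:harnack}
|\nabla\tau|\le C\sqrt\tau\quad\text{ on } B'_2 .
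\end{equation}
For $t\in[0,1]$ let $\xi_t:=(1-t)\xi_f+t\xi_k$. Since $\xi_f-\xi_k=(\nabla\tau,0)$, we have $Y_f'-Y_k'=A\nabla\tau+\tau b$, where
\[
A=\int_0^1\nabla^2_{\xi'\xi'}\Phi\big((x',f),\xi_t\big)\,dt,\qquad b=-\int_0^1\partial_{x_n}\nabla_{\xi'}\Phi\big((x',f+t\tau),\xi_k\big)\,dt .
\]
By \eqref{eq:graph} and the bounds on $g$, the matrix $A$ is uniformly elliptic and $A,b$ are bounded in $C^{0,1/4}$, with dimensional constants. By \eqref{eq:divY},
\[
|\dv(A\nabla\tau+\tau b)|\le C\quad\text{ in } B_4' .
\]
Fix $x'\in B'_2$. If $\tau(x')=0$, then $x'$ is a minimum point and $\nabla\tau(x')=0$. Otherwise, let $\rho:=\sqrt{\tau(x')}/2\le1$. The function $\tilde\tau(y):=\rho^{-2}\tau(x'+\rho y)$ is nonnegative, equals $4$ at the origin, and solves in $B_1'$ an equation of the same type, with the same bounds. The Harnack inequality \cite[Theorems 8.17 and 8.18]{GT} gives $\tilde\tau\le C$ on $B'_{1/8}$, and the interior estimate \cite[Theorem 8.32]{GT} gives $|\nabla\tilde\tau(0)|\le C$. This is \eqref{eq:harnack}.

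Next, we claim that on $Q_0$, for all $\sigma\in[0,1]$,
\begin{equation}\label{eq:two}
|W_k-W_f|\le C\sqrt\tau,\qquad|\xi_\sigma\cdot(W_k-W_f)|\le C\tau .
\end{equation}
We have $W_k-W_f=a_k(Y_k-Y_f)+(a_k-a_f)Y_f$ and $|a_k-a_f|\le C_0\tau$, so it is enough to prove the same bounds for $Y_k-Y_f$. Up to an error of size at most $C\tau$, this difference equals
\[
\int_0^1\nabla^2_\xi\Phi\big((x',f),\xi_t\big)(\xi_k-\xi_f)\,dt ,
\]
and the first bound follows from \eqref{eq:harnack}. Since $\Phi$ is one-homogeneous in $\xi$, the symmetric matrix in the integrand annihilates $\xi_t$. When we multiply by $\xi_\sigma$, we can therefore replace $\xi_\sigma$ with $\xi_\sigma-\xi_t$. The result is bounded by $C|\nabla\tau|^2\le C\tau$, which proves the second bound.
\medskip

\textit{Step four: finitely many graphs.}

Let $f_1\le\dots\le f_m$ belong to $\mathcal F$, and write $W_i:=W_{f_i}$. We separate the graphs by setting $\ell_i:=f_i+i/m^2$, and for $1\le i<m$ we define on $Q_0$ the Lipschitz functions
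\[
H_i:=\ell_{i+1}-\ell_i,\qquad\sigma_i(x):=\min\Big\{1,\max\Big\{0,\frac{x_n-\ell_i(x')}{H_i(x')}\Big\}\Big\} .
\]
We consider the field
\[
W:=W_1+\sum_{i=1}^{m-1}\sigma_i\,(W_{i+1}-W_i).
\]
It equals $W_1$ in the layer $L_0:=\{x_n\le\ell_1\}$, it equals $W_m$ in $L_m:=\{x_n\ge\ell_m\}$, and it equals $(1-\sigma_i)W_i+\sigma_iW_{i+1}$ in $L_i:=\{\ell_i\le x_n\le\ell_{i+1}\}$. In particular, $N(x,W)\le1$, and $W=W_i$ on the graph of $\ell_i$.

By the Leibniz rule $\dv W$ is a function, equal almost everywhere to a convex combination of the functions $\dv W_i$ plus $\sum_i\nabla\sigma_i\cdot(W_{i+1}-W_i)$. The gradient of $\sigma_i$ vanishes almost everywhere outside $L_i$, while in the interior of $L_i$
\[
\nabla\sigma_i=\frac{(1-\sigma_i)\,\xi_{f_i}+\sigma_i\,\xi_{f_{i+1}}}{H_i}.
\]
Since $H_i\ge f_{i+1}-f_i$, the second estimate in \eqref{eq:two}, together with \eqref{eq:Wf}, gives
\begin{equation}\label{eq:divW}
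|\dv W|\le C\quad\text{ in } Q_0 .
\end{equation}

We now prove that
\begin{equation}\label{eq:holW}
|W(x)-W(y)|\le C|x-y|^{1/4}\quad\text{ for all } x,y\in Q_0 .
\end{equation}
Let $\delta:=|x-y|$, and assume first that $x,y$ lie in the same layer. For $L_0$ and $L_m$ we just use \eqref{eq:Wf}. For the other layers, the identity $x_n-\ell_i=\sigma_iH_i$ and the Lipschitz bounds on $\ell_i$ and $H_i$ show that $|\sigma_i(x)-\sigma_i(y)|\le\min\{1,C\delta/H_i(x')\}$. Hence \eqref{eq:Wf} and \eqref{eq:two} give
\[
|W(x)-W(y)|\le C\delta^{1/4}+C\min\Big\{1,\frac{\delta}{H_i(x')}\Big\}\sqrt{H_i(x')}\le C\delta^{1/4}.
\]
If instead $x\in L_i$ and $y\in L_j$ with $i<j$, the segment $[x,y]$ meets the graph of $\ell_{i+1}$ at a point $p\in L_i$ and the graph of $\ell_j$ at a point $q\in L_j$. The pairs $x,p$ and $q,y$ are covered by the previous case. Moreover, $(f_j-f_{i+1})(q')\le(\ell_j-\ell_{i+1})(q')\le2\delta$, so that
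\[
|W(p)-W(q)|\le|W_{i+1}(p)-W_{i+1}(q)|+|W_{i+1}(q)-W_j(q)|\le C\delta^{1/4}+C\delta^{1/2}.
\]
This proves \eqref{eq:holW}. None of the constants depends on $m$.
\medskip

\textit{Step five: conclusion.}

We choose a sequence in $\mathcal F$, possibly with repetitions, which is dense in $\mathcal F$ for the norm of $C^1(\overline{B_2'})$, and we apply Step four to its first $m$ elements, suitably reordered. By the Arzel\`a--Ascoli theorem, a subsequence of the resulting fields converges uniformly to a field $W$ satisfying $N(x,W)\le1$, \eqref{eq:divW} and \eqref{eq:holW}. The shifts $i/m^2$ are at most $1/m$. Hence $W=Y_f$ on the graph of each $f$ in the sequence, and by density on the graph of each $f\in\mathcal F$. The field $W/J$, brought back to the original coordinates, has the required properties.
\end{proof}

The coarea formula extends the result from sets to functions without affecting the bound on the length.

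\begin{corollary}\label{cor:local}
Let $2\le n\le7$, $g\in\cG$, and let $u$ be a $2$-minimizing function in $(B_1,g)$. Then there is a field $Z$ on $B_s$ which satisfies (1) and (2) of Theorem \ref{thm:local} and $Du=Z|Du|$ in $B_s$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:levels}, we can apply Theorem \ref{thm:local} to the sets $E_t=\{u>t\}$, with $t$ outside a negligible set. Then we integrate (3) in $t$, recalling that $Du=\int_\R D\chi_{E_t}\,dt$ and $|Du|=\int_\R|D\chi_{E_t}|\,dt$.
\end{proof}

\section{Regularization with no loss in the norm}\label{sec:main}

In this section we assume $2\le n\le7$, and we fix $F\in\cX(M)$ with $|F|\le1$ and a scale function $r$ for $F$. Given $T\in\cZ(M)$ with $\cD_F(T)<+\infty$ and $\lambda>0$, we define
\begin{equation}\label{eq:m}
m(\lambda):=\inf\Big\{\cD_F(T+Dv)+\lambda\int_M\frac{|v|}{r}\,dV:\ v\in BV_\loc(M)\Big\}.
\end{equation}
The function $m$ is nondecreasing, and $0\le m\le\cD_F(T)$. We start with the estimate \eqref{eq:intro_key}.

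\begin{proposition}\label{prop:onescale}
There is a dimensional constant $K\ge8$ with the following property. For every $T\in\cZ(M)$ with $\cD_F(T)<+\infty$ and every $\lambda\ge2$, there is a continuous field $Z_\lambda$ on $M$ such that $|Z_\lambda|\le1$,
\begin{equation}\label{eq:oscZ}
\osc_{Z_\lambda}(x,y)\le C\min\Big\{1,\frac{\lambda\,d(x,y)}{r(x)}\Big\}^{1/4}\quad\text{ whenever } d(x,y)<r(x),
\end{equation}
and
\begin{equation}\label{eq:key}
\cD_{Z_\lambda}(T)\le\cD_F(T)-m(\lambda)+K\big(m(\lambda)-m(\lambda/2)\big).
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step one: the penalized problem.}

For a compactly supported Lipschitz function $\varphi:M\to[0,1]$, formula \eqref{eq:pairing} gives
\begin{equation}\label{eq:localized}
\int\varphi\,de_F(T+Dv)=\int\varphi\,d|T+Dv|-\int\varphi\,d(F,T)+\int v\,\dv(\varphi F)\,dV .
\end{equation}
A minimizing sequence for \eqref{eq:m} is bounded in $L^1_\loc(M)$, and then in $BV_\loc(M)$ by \eqref{eq:localized}. The right-hand side of \eqref{eq:localized} is lower semicontinuous for the $L^1_\loc$ convergence of $v$, hence so is its supremum over $\varphi$, which is $\cD_F(T+Dv)$. Thus a minimizer $v$ exists. We set
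\[
S:=T+Dv,\qquad I:=\int_M\frac{|v|}r\,dV,
\]
so that $m(\lambda)=\cD_F(S)+\lambda I$. Using $v$ as a competitor for $m(\lambda/2)$, we obtain
\begin{equation}\label{eq:drop}
\lambda I\le2\big(m(\lambda)-m(\lambda/2)\big).
\end{equation}
If $w\in BV(M)$ has compact support in an open set $U\Subset M$, then $(F,Dw)(M)=-\int w\dv F\,dV$. Comparing $v$ with $v+w$ and using $|\dv F|\le1/r$, we get
\begin{equation}\label{eq:Smin}
|S|(U)\le|S+Dw|(U)+(\lambda+1)\int\frac{|w|}r\,dV .
\end{equation}
\smallskip

\textit{Step two: a field which calibrates $S$.}

Let $s$ be given by Theorem \ref{thm:local}, and let $x_i,\rho_i,\zeta_i$ be given by Lemma \ref{lem:scale}. In $B(x_i,\rho_i)$ we have $S=Du_i$ for some $u_i$. In the same ball $r\ge\frac9{10}r(x_i)$, so that $(\lambda+1)/r\le2/\rho_i$, because $\lambda\ge2$. By \eqref{eq:Smin}, the function $u_i\circ\Psi_{x_i,\rho_i}$ is $2$-minimizing in $B_1$ for the rescaled metric. Corollary \ref{cor:local} then provides a field $Z_i$ on $B(x_i,s\rho_i)$ with
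\[
|Z_i|\le1,\qquad|\dv Z_i|\le C/\rho_i,\qquad S=Z_i|S|,\qquad\osc_{Z_i}(x,y)\le C\big(d(x,y)/\rho_i\big)^{1/4}.
\]
We define $Z_\lambda:=\sum_i\zeta_iZ_i$. By Lemma \ref{lem:scale},
\begin{equation}\label{eq:Zlambda}
|Z_\lambda|\le1,\qquad|\dv Z_\lambda|\le\frac{C\lambda}r,\qquad(Z_\lambda,S)=|S| .
\end{equation}
Estimate \eqref{eq:oscZ} is trivial unless $\lambda d(x,y)/r(x)$ is smaller than a fixed dimensional constant. In that case, if $x$ or $y$ belongs to $\supp\zeta_i$, then both points and the geodesic between them lie in $B(x_i,s\rho_i)$. There are at most $C$ such indices, and \eqref{eq:oscZ} follows from the bounds on $Z_i$ and $\nabla\zeta_i$.
\medskip

\textit{Step three: the defect on $T$.}

Since $T=S-Dv$, the last identity in \eqref{eq:Zlambda} implies that
\[
e_{Z_\lambda}(T)-e_F(T)=(F-Z_\lambda,T)=-e_F(S)-(F-Z_\lambda,Dv)
\]
as measures. We integrate the compactly supported function $\varphi_k:=\sum_{i\le k}\zeta_i$, which satisfies $|\nabla\varphi_k|\le C\lambda/r$. By \eqref{eq:pairing} and \eqref{eq:Zlambda},
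\begin{align*}
\int\varphi_k\,de_{Z_\lambda}(T)&=\int\varphi_k\,de_F(T)-\int\varphi_k\,de_F(S)+\int v\,\dv\big(\varphi_k(F-Z_\lambda)\big)\,dV\\
&\le\int\varphi_k\,de_F(T)-\int\varphi_k\,de_F(S)+C_1\lambda I
\end{align*}
for a dimensional constant $C_1$. As $k\to\infty$, monotone convergence yields
\[
\cD_{Z_\lambda}(T)\le\cD_F(T)-\cD_F(S)+C_1\lambda I=\cD_F(T)-m(\lambda)+(C_1+1)\lambda I .
\]
In view of \eqref{eq:drop}, we obtain \eqref{eq:key} with $K:=\max\{8,2(C_1+1)\}$.
\end{proof}

We now define the exponent $\alpha=\alpha(n)$ by
\[
2^{-\alpha}=q:=1-\frac1K .
\]
Since $K\ge8$, we have $0<\alpha<1/4$. For a dimensional constant $C_*$, to be chosen in the next proof, we let $\cK$ be the set of continuous fields $Z$ on $M$ such that
\begin{equation}\label{eq:K}
|Z|\le1\quad\text{ and }\quad\osc_Z(x,y)\le C_*\Big(\frac{d(x,y)}{r(x)}\Big)^\alpha\ \text{ whenever } d(x,y)<r(x).
\end{equation}
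The set $\cK$ is convex and contained in $C^{0,\alpha}_\loc(M;TM)$, and it is compact with respect to locally uniform convergence.

\begin{proposition}\label{prop:average}
For every $T\in\cZ(M)$ with $\cD_F(T)<+\infty$ there exists $Z\in\cK$ such that $\cD_Z(T)\le\cD_F(T)$.
\end{proposition}

\begin{proof}
With the fields of Proposition \ref{prop:onescale}, we set
\[
Z:=\sum_{j=1}^\infty(1-q)q^{j-1}Z_{2^j}.
\]
The weights add up to $1$, so $|Z|\le1$. If $t:=d(x,y)/r(x)\in(0,1)$, then \eqref{eq:oscZ} and the inequality $\alpha<1/4$ give
\[
\osc_Z(x,y)\le C\sum_{2^jt\le1}2^{-j\alpha}(2^jt)^{1/4}+C\sum_{2^jt>1}2^{-j\alpha}\le C_*t^\alpha ,
\]
and this fixes $C_*$. Let $m_j:=m(2^j)$. By monotone convergence, $\cD_Z(T)$ is the corresponding weighted sum of the numbers $\cD_{Z_{2^j}}(T)$. Since $(1-q)K=1$, estimate \eqref{eq:key} gives
\begin{align*}
\cD_Z(T)-\cD_F(T)&\le\sum_{j=1}^\infty q^{j-1}\big(-(1-q)m_j+m_j-m_{j-1}\big)\\
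&=\sum_{j=1}^\infty\big(q^jm_j-q^{j-1}m_{j-1}\big)=-m_0\le0,
\end{align*}
where we used that the sequence $(m_j)$ is bounded.
\end{proof}

It remains to find one field which works for all $T$.

\begin{theorem}\label{thm:main}
Let $2\le n\le7$, let $F\in\cX(M)$ satisfy $|F|\le1$, and let $r$ be a scale function for $F$. Then there exists a field $G\in C^{0,\alpha}_\loc(M;TM)$ which satisfies \eqref{eq:K} and
\begin{equation}\label{eq:main}
\cD_G(T)\le\cD_F(T)\quad\text{ for all } T\in\cZ(M).
\end{equation}
In particular,
\begin{enumerate}
\item $G$ calibrates every $T\in\cZ(M)$ which is calibrated by $F$;
\item $\int_MG\cdot dT=(F,T)(M)$ for all $T\in\cZ(M)$ with $|T|(M)<+\infty$;
\item $\dv G=\dv F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only the measures with $\cD_F(T)<+\infty$ matter, and they form a convex cone. For such a $T$, the function
\[
\psi_T(Z):=\cD_Z(T)-\cD_F(T)\in(-\infty,+\infty]
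\]
is convex, bounded from below and, by Fatou's lemma, lower semicontinuous on $\cK$. Its value is the total mass of the signed measure $(F,T)-Z\cdot T$, which is linear in $T$ and has finite negative part. Therefore
\begin{equation}\label{eq:additive}
\psi_{t_1T_1+\dots+t_kT_k}=t_1\psi_{T_1}+\dots+t_k\psi_{T_k}\quad\text{ for all } t_1,\dots,t_k>0 .
\end{equation}
We have to show that the closed subsets $\{\psi_T\le0\}$ of $\cK$ have a common point. By compactness, it is enough to consider finitely many measures $T_1,\dots,T_k$, and to show that the origin belongs to
\[
A:=\big\{a\in\R^k:\text{ there is } Z\in\cK\text{ with }\psi_{T_i}(Z)\le a_i\text{ for all } i\big\}.
\]
The set $A$ is closed and convex, and it is stable under the addition of vectors with nonnegative entries. If $0\notin A$, there is thus $t\in[0,+\infty)^k$ with $t\cdot a\ge1$ for all $a\in A$. The entries of the elements of $A$ are bounded from below, so after slightly increasing $t$ we may assume that all $t_i$ are positive and $t\cdot a\ge1/2$ on $A$. By \eqref{eq:additive} and Proposition \ref{prop:average}, applied to $\sum_it_iT_i$, there is $Z\in\cK$ with $\sum_it_i\psi_{T_i}(Z)\le0$. Then all the numbers $\psi_{T_i}(Z)$ are finite and form a vector of $A$, which is a contradiction. This proves \eqref{eq:main}.

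Point (1) is immediate. Point (2) follows by applying \eqref{eq:main} to $T$ and $-T$, and (3) is the case $T=D\varphi$ of (2), with $\varphi\in C^\infty_c(M)$.
\end{proof}

\section{Minimizers, cohomology classes and perimeter bounds}\label{sec:appl}

We first characterize the minimizers of the total variation with a locally bounded forcing term.

\begin{corollary}\label{cor:EL}
Let $2\le n\le7$, $T\in\cZ(M)$ and $h\in L^\infty_\loc(M)$. The following are equivalent:
\begin{enumerate}
\item $|T|(U)\le|T+Dw|(U)+\int hw\,dV$ for all open sets $U\Subset M$ and all $w\in BV(M)$ with compact support in $U$;
\item there is $G\in C^{0,\alpha}_\loc(M;TM)$ with $|G|\le1$, $\dv G=h$ and $T=G|T|$.
\end{enumerate}
In particular, every $0$-minimizing function and every $0$-minimizing set in $M$ is calibrated by a divergence-free field of class $C^{0,\alpha}_\loc$.
\end{corollary}

\begin{proof}
If (2) holds, then $|T+Dw|(U)\ge\int_UG\cdot d(T+Dw)=|T|(U)-\int hw\,dV$.

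Assume (1). We recall the duality argument, valid in every dimension, which gives a bounded field. On the space of vector measures $R$ with compact support, consider the sublinear functional
\[
p(R):=\lim_{t\to0^+}\frac{|T+tR|(U)-|T|(U)}t\le|R|(M),
\]
where $U\Subset M$ is any open set containing $\supp R$. By (1), the linear functional $Dw\mapsto-\int hw\,dV$ is well defined on the gradients of compactly supported $BV$ functions, and it is dominated by $p$. Let $\Xi\le p$ be a Hahn--Banach extension. On absolutely continuous measures, $\Xi$ is represented by a field $F$ with $|F|\le1$, and testing with smooth $w$ gives $\dv F=h$. Let $\varphi\in C^1_c(M)$ be supported in a ball where $T=Du$. Since $p(\pm\varphi T)=\pm\int\varphi\,d|T|$ and $\varphi T=D(\varphi u)-u\nabla\varphi\,V$, we get
\[
\int\varphi\,d|T|=\Xi(\varphi T)=-\int u\,(h\varphi+F\cdot\nabla\varphi)\,dV=\int\varphi\,d(F,T).
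\]
Thus $F$ calibrates $T$, and Theorem \ref{thm:main} gives (2).

Finally, if $E$ is a $0$-minimizing set, then $T=D\chi_E$ satisfies (1) with $h=0$. Indeed, the coarea formula gives $|D(\chi_E+w)|(U)\ge\int_0^1P(\{\chi_E+w>t\};U)\,dt\ge P(E;U)$.
\end{proof}

Next we answer the question raised in the introduction. Forms of class $C^{0,\alpha}$ are understood to be closed in the sense of distributions.

\begin{corollary}\label{cor:closed}
Let $M$ be closed and oriented, with $2\le n\le7$.
\begin{enumerate}
\item Every class $c\in H^{n-1}(M;\R)$ contains a closed form $\theta$ of class $C^{0,\alpha}$ with $\max_M|\theta|=\|c\|$.
\item If an integral $(n-1)$-cycle $\Sigma$ minimizes the mass in its integral homology class, then there is a closed form $\theta$ of class $C^{0,\alpha}$, with $|\theta|\le1$, which restricts to the volume form of $\Sigma$.
\end{enumerate}
The $C^{0,\alpha}$ norm of $\theta$ is at most a constant depending only on $(M,g)$ times $\max_M|\theta|$.
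\end{corollary}

\begin{proof}
Contraction with the volume form identifies vector fields with $(n-1)$-forms. It turns length into comass and divergence-free fields into closed forms. By Poincar\'e duality, the class of such a field $F$ is determined by the integrals $\int F\cdot\omega\,dV$, with $\omega$ a smooth closed $1$-form.

To prove (1), we may assume $\|c\|=1$. A weak--$*$ limit of a minimizing sequence in \eqref{eq:comass} gives a divergence-free field $F$ in the class $c$ with $|F|\le1$. By Theorem \ref{thm:main}(2) the field $G$ belongs to the same class. Its maximum length cannot be less than $1$, because a continuous closed form is a uniform limit of smooth forms in its class.

As for (2), by \cite[5.10]{Fed} the cycle $\Sigma$ also minimizes the mass among the real cycles homologous to it. The vector measure $T$ given by the unit normal of $\Sigma$ times its mass measure belongs to $\cZ(M)$, and the measures $T+Dw$ correspond to such real cycles. Hence Corollary \ref{cor:EL} applies with $h=0$.

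In both cases we can take a constant scale function depending only on $(M,g)$, and the last assertion follows from \eqref{eq:K}.
\end{proof}

We now return to the perimeter bound in Euclidean space.

\begin{corollary}\label{cor:PB}
Let $\Omega\subset\R^n$ be open, with $2\le n\le7$, and let $h\in L^\infty_\loc(\Omega)$ and $L>0$. Then \eqref{eq:PB} holds if and only if there is $G\in C^{0,\alpha}_\loc(\Omega;\R^n)$ with $\dv G=h$ and $|G|\le L$.
\end{corollary}

\begin{proof}
The existence of $G$ implies \eqref{eq:PB} by the Gauss--Green formula. For the converse we first argue as in \cite[Proposition 4.19 and Lemma 4.21]{CL}. If $\varphi\in C^\infty_c(\Omega)$, the sets $\{\pm\varphi>t\}$ are smooth and relatively compact in $\Omega$ for a.e. $t>0$. The layer-cake and coarea formulas then give
\[
\Big|\int_\Omega h\varphi\,dx\Big|\le L\int_0^{+\infty}\big(P(\{\varphi>t\})+P(\{-\varphi>t\})\big)\,dt=L\int_\Omega|\nabla\varphi|\,dx .
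\]
By the Hahn--Banach theorem there is $F\in L^\infty(\Omega;\R^n)$ with $|F|\le L$ and $\dv F=h$. We apply Theorem \ref{thm:main} to $F/L$ on each connected component of $\Omega$.
\end{proof}

For instance, if $L=1$ and $h$ is the Cheeger constant of $\Omega$, we see that the maximal flow problem of Strang \cite{Str} has a solution which is continuous in $\Omega$.

\begin{remark}\rm
If $\Omega$ is a bounded Lipschitz domain and $\dv F\in L^\infty(\Omega)$, then points (2) and (3) of Theorem \ref{thm:main}, with $T=D\varphi$ and $\varphi\in C^1(\overline\Omega)$, show that $F$ and $G$ have the same normal trace on $\partial\Omega$. Thus boundary conditions are preserved. As an example, for $f\in L^\infty(\Omega)$ the minimizer $u$ of $|Du|(\Omega)+\frac12\int_\Omega(u-f)^2\,dx$ is bounded, and $Du$ is calibrated by a field with divergence $u-f$ and zero normal trace \cite{ACM}. For $n\le7$ this dual solution can be chosen in $C^{0,\alpha}_\loc(\Omega;\R^n)$. It is known that a Lipschitz one need not exist \cite{BTW}.
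\end{remark}

We conclude with two examples on the limits of these results. The first is based on the familiar obstruction given by singular cones; for the failure of Corollary \ref{cor:closed} when $n\ge8$ we refer to \cite[Theorem 1.3]{Liu}.

\begin{example}\label{ex:cone}\rm
For every $n\ge8$ there is a $0$-minimizing cone $\Gamma\subset\R^n$ whose boundary is smooth except at the origin and is not a hyperplane \cite{BDG,Law}. The duality argument in the proof of Corollary \ref{cor:EL} gives a divergence-free field $F_0$ with $|F_0|\le1$ which calibrates $D\chi_\Gamma$. A continuous field with this property would coincide with the inner normal on $\partial\Gamma\setminus\{0\}$, which has no limit at the origin. Hence Theorem \ref{thm:main} and Corollary \ref{cor:EL} fail.

Now let $E$ be a bounded open set which is smooth away from the origin and agrees with $\Gamma$ in $B_1$. Let $X$ be a smooth field on $\R^n\setminus\{0\}$ with bounded support and $|X|\le1$, which extends the inner normal of $E$. Let $\varphi\in C^\infty_c(B_1;[0,1])$ be equal to $1$ near the origin. The field $F:=\varphi F_0+(1-\varphi)X$ calibrates $D\chi_E$, and $h:=\dv F$ is bounded and satisfies \eqref{eq:PB} with $L=1$ and $\Omega=\R^n$. If $G$ were continuous with $|G|\le1$ and $\dv G=h$, then
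\[
\int G\cdot dD\chi_E=-\int_Eh\,dx=P(E),
\]
so that $G$ would again coincide with the normal of $\Gamma$ near the origin. Hence Corollary \ref{cor:PB} fails as well.
\end{example}

\begin{example}\label{ex:half}\rm
Let $2\le n\le7$, and consider the nested sets $E_1=\{x_n>0\}$ and $E_2=\{x_n>|x'|^2/n\}$. Their inner normals, extended so as to be independent of $x_n$, have divergence bounded by $2$. Thus both sets are $2$-minimizing for the Euclidean metric, and Theorem \ref{thm:local} gives a field $F\in\cX(B_s)$ with $|F|\le1$ which calibrates both of them. Any continuous field $G$ satisfying \eqref{eq:main} equals the inner normal on both boundaries. Its values at $(x',0)$ and $(x',|x'|^2/n)$ then differ by a quantity comparable with $|x'|$. Therefore Theorem \ref{thm:main} cannot hold with an exponent larger than $1/2$.
\end{example}

\end{document}
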